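\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rems}{Remarks}

\newcommand{\Zset}{\mathbb Z}
\newcommand{\Qset}{\mathbb Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\bG}{\mathbf G}
\newcommand{\Hair}{\operatorname{Hair}}

\title{Torsion of every prime order in the $Y$-filtration\\ of knots and homology cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The graded quotients $Y_n/Y_{n+1}$ of the Goussarov--Habiro filtration are finitely generated abelian groups, known rationally through the LMO invariant. For homology cylinders, torsion of orders 2 and 3 has been found in them. We show that every prime $p$ occurs, in infinitely many degrees, and already for knots in $S^3$. For all but finitely many $p$ it occurs in some degree at most $288p$. The grope cobordism groups of knots also contain elements of every prime order. The proof uses the surgery formula to show that a piece of the LMO invariant of the $p$-fold branched cover is of finite type modulo each power of $p$. This piece is non-zero on a known element of the kernel of the hair map.
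\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The order of the first homology of the double branched cover of a knot $K$ is $|\Delta_K(-1)|$. In terms of the coefficients of the Conway polynomial,
\begin{equation}\label{det}
\Delta_K(-1)=1-4a_2(K)+16a_4(K)-64a_6(K)+\cdots .
\end{equation}
The left side is not a finite type invariant, but two things can be read from the right side. First, it becomes a finite type invariant modulo every power of 2. Second, these reductions tell us nothing new, because each of them comes from an integer-valued finite type invariant.

In this article we replace 2 by any prime $p$, and the order of the homology by a piece of the LMO invariant of the $p$-fold branched cover. The first observation survives. The second has no counterpart within a fixed loop order, and this forces torsion into the theory.

The theory in question is that of Goussarov and Habiro \cite{Go,Ha}. Two 3-manifolds, or two knot exteriors, are \emph{$Y_n$-equivalent} if they are related by surgeries on connected claspers with $n$ trivalent vertices. For knots in homology spheres, and for homology cylinders over a surface, the $Y_n$-trivial objects modulo $Y_{n+1}$-equivalence form a finitely generated abelian group. Rationally it is a space of Jacobi diagrams \cite{CHM,HM}, so what remains to be understood is its torsion.

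For homology cylinders, Massuyeau and Meilhan described the 2-torsion in degree one \cite{MM}. Conant, Schneiderman and Teichner found 2-torsion in the higher odd degrees \cite{CST}. Nozaki, Sato and Suzuki found more by reducing the LMO functor modulo the integers \cite{NSS1}, and then showed that the non-trivial torsion elements in degree six have order 3 \cite{NSS2}. The structure of the torsion as a symplectic module is studied in \cite{FMS}. For knots, Conant and Teichner found 2-torsion in low degrees of the closely related grope filtration \cite{CT2}. To our knowledge, it has been open whether any prime larger than 3 occurs in any of these groups.

Our main theorem (Theorem \ref{main}) says that every prime does:
\begin{quote}\em
For every prime $p$ there are infinitely many $n$ for which some knot $K\subset S^3$ is $Y_n$-trivial and not $Y_{n+1}$-trivial, while the connected sum of $p$ copies of $K$ is $Y_{n+1}$-trivial.
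\end{quote}
The corresponding statement for homology cylinders follows, over any surface with non-zero first homology.

Part of the method resembles Kricker's surgery formula for the 2-loop piece \cite{Kr}. There, the effect of surgery on a sublink is found by gluing chords and counting loops, and a matrix over a group ring is handled by expanding it as a series about its augmentation. That series converges because $t-1$ is formally small. We use a similar expansion in $\Zset[t]/(t^p-1)$, where $t-1$ is $p$-adically small.

Section 1, ``The $Y$-filtration and the LMO invariant of a pair'', sets out the rational theory. Section 2, ``The linking matrix of a branched cover'', carries out the expansion just mentioned. Section 3, ``The loop expansion and the hair map'', builds a combination of knots whose LMO invariant has no terms with fewer than 18 loops. It rests on Vogel's zero divisor \cite{Vo}, in the way found by Patureau-Mirand \cite{PM}.

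Section 4, ``Surgery on a sublink, upstairs'', proves the analogue of Equation \ref{det} and shows that the branched cover does see that combination. The two facts are played against each other in Section 5, ``Torsion''. Section 6 transfers the result to homology cylinders and to gropes.

\medskip\noindent{\bf Other sources}\quad
The LMO invariant of a cyclic branched cover was related to the loop expansion by Garoufalidis and Kricker \cite{GK2}, and Lemma \ref{values} is a simple instance of that relation. The idea of obtaining finite type invariants by reducing other invariants modulo powers of a prime is familiar from quantum $SO(3)$ invariants; see \cite{CM}.

\section{The $Y$-filtration and the LMO invariant of a pair}

\paragraph{$Y$-graphs}
A \emph{pair} $(M,K)$ is an oriented knot in an oriented integral homology sphere, up to diffeomorphism. Pairs form a commutative monoid $\cK$ under connected sum. Its unit is the \emph{trivial pair} $(S^3,O)$, where $O$ is the unknot.

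We use $Y$-graphs and claspers as in \cite{Ha,GGP}, always in the exterior of the knot. Surgery on a $Y$-graph replaces a genus 3 handlebody by a homology handlebody in which the same boundary classes die. So it preserves homology, and the linking numbers of curves outside the handlebody. If a leaf is 0-framed and bounds a disc whose interior meets nothing else, then the surgery has no effect.

Let $\bG=(G_1,\ldots,G_m)$ be a family of disjoint $Y$-graphs in $(M,K)$. For $S\subset\{1,\ldots,m\}$, write $(M,K)_S$ for the result of surgery on the $G_i$ with $i\in S$. For a function $f$ of pairs, put
\[
[f;\bG]=\sum_S(-1)^{m-|S|}f\big((M,K)_S\big).
\]
Let $\varepsilon_i\in\{0,1\}$ record whether $i\in S$. Then $f((M,K)_S)$ is a multilinear polynomial in the $\varepsilon_i$, and $[f;\bG]$ is its coefficient of $\varepsilon_1\cdots\varepsilon_m$.

Call $\bG$ \emph{Brunnian} if surgery on every proper subfamily returns $(M,K)$. In that case $[f;\bG]$ is just the change in $f$ under surgery on the whole family.

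A connected clasper with $n$ trivalent vertices becomes a family of $n$ $Y$-graphs when each internal edge is broken into two small Hopf-linked leaves. This family is Brunnian. Indeed, a non-empty proper subfamily contains a $Y$-graph with a missing neighbour. That $Y$-graph has a leaf bounding a disc, so it can be deleted, and we repeat.

Surgeries on such claspers generate $Y_n$-equivalence. Let $\cG_n$ be the set of pairs $Y_n$-equivalent to the trivial pair, modulo $Y_{n+1}$-equivalence.

\paragraph{Diagrams}
A \emph{diagram} is a vertex-oriented unitrivalent graph, and its univalent vertices are its \emph{legs}. Let $\cB$ be the completed rational vector space of diagrams modulo AS and IHX. Let $\cB_n$ be the span of the connected diagrams with $n$ trivalent vertices.

The \emph{Euler degree} of a diagram is the number of its trivalent vertices minus the number of its legs. For a connected diagram with $\ell$ loops it equals $2\ell-2$. The relations are homogeneous, so $\cB_n$ is graded by the number of loops.

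The LMO invariant $Z(M,K)$ of a pair \cite{LMO}, with $K$ 0-framed, lies in $\cB$ after symmetrising the legs. Put $\nu=Z(S^3,O)$. The space $\cB$ has two products: disjoint union $\sqcup$, and the product $\#$ that corresponds to connected sum. For two diagrams, the products differ by terms with fewer legs and more trivalent vertices, hence of higher Euler degree. We work with
\[
z(M,K)=\log_\#\big(Z(M,K)\,\#\,\nu^{-1}\big)=\sum_{n\ge1}z_n(M,K),\qquad z_n(M,K)\in\cB_n .
\]
This is additive under connected sum. Its legless part is the logarithm of the LMO invariant of $M$.

\begin{defn}\label{psi}
Let $D$ be a connected diagram with $n\ge2$ trivalent vertices. In the exterior of $O$, choose one $Y$-graph for each trivalent vertex. For each internal edge, let the two corresponding leaves form a small 0-framed Hopf link. For each leg, let the corresponding leaf be a small 0-framed meridian of $O$. The result of surgery on this Brunnian family is denoted by $\psi(D)$.
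\end{defn}

Any choice of embedding will do. If $D$ has a leg, then the ambient manifold of $\psi(D)$ is $S^3$, because a meridian leaf bounds a disc once $O$ is forgotten.

\begin{thm}[\cite{Go,Ha,GGP,CHM}]\label{GH}
Let $n\ge2$.
\begin{enumerate}
\item The quotient $\cK/Y_{n+1}$ is a finitely generated abelian group, and $z_k$ is well defined on it for $k\le n$.
\item If $D$ is connected with $n$ trivalent vertices, then $\psi(D)$ is $Y_n$-trivial and $z_n(\psi(D))=\pm D$.
\item The homomorphism $z_n\colon\cG_n\to\cB_n$ has finite kernel. Its image consists of the integer combinations of diagrams.
\end{enumerate}
\end{thm}

\begin{rems}
(1)\quad This is the rational classification of Goussarov--Habiro theory for homology solid tori, or equivalently for homology cylinders over the annulus. A proof of the group property is in \cite{Ma}. By clasper calculus \cite{Ha,GGP}, the leaves of a clasper in a solid torus can be cut into meridians of $O$, Hopf-linked pairs and twisted trivial leaves. The last kind contribute only elements of order at most 2. So $\cG_n$ modulo torsion is generated by the $\psi(D)$, and these satisfy AS and IHX. The assertions about $z$ in (1) and (2) are the universality of the LMO invariant \cite[Section 7]{CHM}, and (3) follows. See \cite{HM} for the same theorem over a surface with one boundary component.

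(2)\quad We extend $z$, and every other additive invariant, linearly to formal integer combinations of pairs. Such a combination also has a class in each group $\cK/Y_{n+1}$.
\end{rems}

\section{The linking matrix of a branched cover}

Fix a prime $p$. Write $\Sigma_p(M,K)$ for the $p$-fold cyclic cover of $M$ branched along $K$. Before turning to its LMO invariant, we study how its linking matrix responds to $Y$-surgeries downstairs.

Let $G_1,\ldots,G_n$ be disjoint $Y$-graphs in $(M,K)$. Their leaves may link $K$. By Lemma \ref{present} in the Appendix, there is a framed link
\[
L=L_0\cup L_1\cup\cdots\cup L_n\subset S^3-O
\]
with the following properties.
\begin{enumerate}
\item Every component of $L$ has linking number zero with $O$.
\item Surgery on $L_S=L_0\cup\bigcup_{i\in S}L_i$ turns $(S^3,O)$ into $(M,K)_S$.
\item For $i\ge1$, the link $L_i$ lies in a handlebody $H_i$ that misses the other $L_j$. Surgery on $L_i$ has the effect of a $Y$-surgery in $H_i$.
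\end{enumerate}

Write the linking matrix of $L$ as $D+A$. Here $D$ consists of the diagonal blocks $D_0,\ldots,D_n$, and $A$ consists of the off-diagonal blocks $A_{ij}$. Surgery on any one $L_i$ gives a homology sphere, so $D$ is invertible over $\Zset$.

Surgery on $L_i$ changes the linking number of two other curves by $-u^TD_i^{-1}u'$, where $u$ and $u'$ list their linking numbers with the components of $L_i$. For $i\ge1$ and curves outside $H_i$, there is no change. Applying this to the other components of $L$ and their parallels gives
\begin{equation}\label{LP}
A_{ji}D_i^{-1}A_{ik}=0\qquad(i\ge1,\quad j,k\ne i).
\end{equation}
A block of $AD^{-1}AD^{-1}A$ is a sum of products $A_{hi}D_i^{-1}A_{ij}D_j^{-1}A_{jk}$ with $i\ne j$. At least one of $i,j$ is non-zero, so each product vanishes by (\ref{LP}). Thus
\begin{equation}\label{nil}
(D^{-1}A)^3=0,
\end{equation}
and the same holds for every sublink $L_S$.

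Now pass to $\Sigma_p(S^3,O)=S^3$. Each component of $L$ has $p$ lifts, and surgery on the preimage $\tilde L_S$ of $L_S$ gives $\Sigma_p((M,K)_S)$. Let $\tilde B_S$ be the linking matrix of $\tilde L_S$.

\begin{prop}\label{inverse}
The matrix $\tilde B_S$ is invertible over $\Zset_{(p)}$. Let $C(S)$ be its inverse, extended by zeros to a matrix indexed by all the components of $\tilde L$. For every $r\ge1$, each entry of $C(S)$ is congruent modulo $p^r$ to an integer polynomial in $\varepsilon_1,\ldots,\varepsilon_n$ of degree at most $3pr$.
\end{prop}

\begin{proof}
Let $R=\Zset[t]/(t^p-1)$. Using the deck transformation, regard the linking matrix $\tilde B$ of $\tilde L$ as a matrix over $R$, indexed by the components of $L$. Setting $t=1$ sums linking numbers over lifts, and so returns $D+A$. Define a matrix $X$ over $R$ by $\tilde B=D(1-X)$.

Let $P$ be the diagonal matrix equal to $1$ on block $0$ and to $\varepsilon_i$ on block $i$. It commutes with $D$. Put $X_S=PXP$. By (\ref{nil}), applied to $L_S$, the entries of $X_S^3$ are divisible by $t-1$. Also $(t-1)^p\in pR$. Hence
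\[
X_S^{3pr}\equiv0\pmod{p^r}.
\]
So $\tilde B_S$ is invertible modulo $p$, and
\[
C(S)\equiv\sum_{j=0}^{3pr-1}P(XP)^jD^{-1}\pmod{p^r}.
\]
The $j$th term has $j+1$ factors $P$, and nothing else in it depends on $S$.
\end{proof}

In particular we recover the classical fact that $\Sigma_p(M,K)$ is a rational homology sphere.

\section{The loop expansion and the hair map}

A $Y$-graph is \emph{null} if each of its leaves has linking number zero with the knot. Let $\bG$ be a family of $m$ null $Y$-graphs in the trivial pair, and choose a lift of each to the infinite cyclic cover.

The \emph{contraction} $\langle\bG\rangle$ is formed as follows. Regard each $Y$-graph as a trivalent vertex, and sum over all ways of joining the $3m$ leaves in pairs. Label each new edge by the equivariant linking number of its two leaves, an element of $\Zset[t^{\pm1}]$.

The \emph{hair map} turns a labelled graph into an element of $\cB$. It substitutes $t=e^k$, and reads $k^j$ as $j$ legs attached along the edge.

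\begin{thm}[\cite{GR}; see also \cite{GK1,Mo}]\label{null}
For a family $\bG$ of $m$ null $Y$-graphs in the trivial pair,
\[
[Z;\bG]=\pm\,\nu\sqcup\Hair\langle\bG\rangle+(\text{terms of Euler degree}>m).
\]
The sign depends only on $m$ and on the conventions.
\end{thm}

When $O$ is split from $\bG$, this is the usual formula for the LMO invariant of homology spheres obtained by $Y$-surgery on $S^3$. When $\bG$ is Brunnian, the left side is $Z-\nu$, evaluated on the surgered pair. Since $\#$ and $\sqcup$ agree up to terms of higher Euler degree, that pair satisfies
\begin{equation}\label{zlead}
z=\pm\Hair\langle\bG\rangle+(\text{terms of Euler degree}>m).
\end{equation}

\begin{lem}\label{loops}
Let $D$ be a connected diagram with $\ell\ge2$ loops. Then $\psi(D)$ is obtained from the trivial pair by surgery on a Brunnian family of at least $2\ell-2$ null $Y$-graphs. Hence every term of $z(\psi(D))$ has at least $\ell$ loops.
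\end{lem}

\begin{proof}
Each leg is adjacent to one trivalent vertex. So the number of trivalent vertices adjacent to no leg is at least the Euler degree, $2\ell-2$. The $Y$-graphs at these vertices are null.

Do surgery on the other $Y$-graphs first. They form a proper subfamily, so the result is the trivial pair. The remaining $Y$-graphs are still null there, and they form a Brunnian family. Now apply (\ref{zlead}).
\end{proof}

\paragraph{A diagram killed by a hair}
The one deep algebraic fact we need is the following.

\begin{thm}[Vogel {\cite[Section 8]{Vo}}; see \cite{PM}]\label{vogel}
There is an integer combination $\beta=\sum_ja_j\beta_j$ of connected diagrams, each with two legs and $32$ trivalent vertices, with the following properties over $\Qset$, modulo AS and IHX.
\begin{enumerate}
\item The closed diagram $\bar\beta=\sum_ja_j\bar\beta_j$, obtained by joining the two legs, is non-zero.
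\item The diagram with three labelled legs obtained by attaching a new trivalent vertex to a leg of $\beta$ is zero.
\end{enumerate}
\end{thm}

Vogel's algebra $\Lambda$ contains a non-zero element of degree 15 that is annihilated by the generator of degree one. Inserting a multiple of it at one vertex of the wheel with two legs gives $\beta$.

Patureau-Mirand's observation is this. Let $\bar\beta_j(t)$ be $\bar\beta_j$ with the label $t$ on the joining edge. In the hair expansion of $\sum_ja_j\bar\beta_j(t)$, every term with a leg has a trivalent vertex next to $\beta$. So
\begin{equation}\label{kernel}
\Hair\Big(\sum_ja_j\big(\bar\beta_j(t)-\bar\beta_j\big)\Big)=0.
\end{equation}

We realise this identity by pairs. For each $j$, take the 32 $Y$-graphs of Definition \ref{psi} for $\bar\beta_j$, in a ball missing $O$. Choose the signs of the clasps so that their contraction is $\bar\beta_j$. Call this family $\bG_j^0$.

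Next, take one of the two $Y$-graph edges that lead to the clasp of the joining edge, and pass it once through $O$. Done in the appropriate direction, this gives a family $\bG_j^1$ with contraction $\bar\beta_j(t)$. Both families are null and Brunnian. Let $\kappa_j^0$ and $\kappa_j^1$ be the pairs obtained by surgery on them, and set
\[
x=\sum_ja_j(\kappa_j^1-\kappa_j^0).
\]

\begin{lem}\label{x}
The class of $x$ in $\cK/Y_{32}$ is zero, and every term of $z(x)$ has at least $18$ loops. Forgetting the knots sends $x$ to the zero combination of homology spheres.
\end{lem}

\begin{proof}
The first claim is Theorem \ref{GH}(2). By (\ref{zlead}) and (\ref{kernel}), the terms of $z(x)$ have Euler degree greater than 32. They are connected, so they have at least 18 loops. Finally, $\bG_j^0$ and $\bG_j^1$ are isotopic in $S^3$.
\end{proof}

\section{Surgery on a sublink, upstairs}

For a rational homology sphere $N$, let $Z(N)$ be the LMO invariant normalised as the \AA rhus integral \cite{BGRT}. It is multiplicative under connected sum. We recall its surgery formula.

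Let $N$ be surgery on a framed link $J\subset S^3$ with linking matrix $B$. Take the Kontsevich integral of $J$ in the LMO normalisation, cut each component at a base point, and symmetrise the legs. The result has legs labelled by the components of $J$, and it has the form
\[
\exp_\sqcup\Big(\tfrac12\sum_{a,b}B_{ab}\;{}_a\!\frown_b\Big)\sqcup Y_J ,
\]
where ${}_a\!\frown_b$ is a chord and no diagram in $Y_J$ has a chord as a component.

For a symmetric matrix $C$, let $\langle C,Y_J\rangle$ be the sum over all ways of joining the legs of $Y_J$ in pairs, with a factor $-C_{ab}$ for each $a$-leg joined to a $b$-leg. Then
\begin{equation}\label{aarhus}
Z(N)=U_+^{-\sigma_+}\,U_-^{-\sigma_-}\,\langle B^{-1},Y_J\rangle .
\end{equation}
Here $\sigma_\pm$ count the positive and negative eigenvalues of $B$, and $U_\pm$ is the value of the bracket for the $\pm1$-framed unknot.

We use two standard properties of these series. The series $Y$ of a sublink is obtained from $Y_J$ by discarding the diagrams with a leg on a deleted component. By mirror symmetry, the terms of $U_+$ and $U_-$ with $2d$ vertices differ by the sign $(-1)^d$.

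By Theorem \ref{vogel}(1) there is a linear functional $W$ on closed diagrams with $W(\bar\beta)\ne0$. We take it to vanish on all diagrams except the connected ones with 32 vertices. Then $W(ab)=W(a)+W(b)$ for any series $a,b$ with constant term 1.

A trivalent graph with 32 vertices has 48 edges, and each joined pair of legs of $Y_J$ makes a separate edge. So $W\langle C,Y_J\rangle$ is a polynomial of degree at most 48 in the entries of $C$. By Lemma \ref{denom} in the Appendix, its coefficients have a common denominator that is independent of $J$. We multiply $W$ by a positive integer, once and for all, so that these coefficients, $W(U_+)$, and
\[
w=W(\bar\beta)
\]
are all integers. None of these choices involves $p$.

\begin{defn}
$v_p(M,K)=W\big(Z(\Sigma_p(M,K))\big)$.
\end{defn}

The branched cover of a connected sum is the connected sum of the branched covers, so $v_p$ is additive. Here is the analogue of Equation \ref{det}.

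\begin{thm}\label{cont}
The invariant $v_p$ takes values in $\Zset_{(p)}$. For any family $\bG$ of more than $144pr$ $Y$-graphs in any pair,
\[
[v_p;\bG]\equiv0\pmod{p^r}.
\]
In particular, $v_p$ modulo $p^r$ is a homomorphism on $\cK/Y_{144pr+1}$.
\end{thm}

\begin{proof}
Take the link $L$ of Section 2 and apply (\ref{aarhus}) to $\tilde L_S$. Extending $\tilde B_S^{-1}$ by zeros has the effect of discarding the diagrams with legs on deleted components. So the bracket is $\langle C(S),Y_{\tilde L}\rangle$.

Since $16$ is even, $W(U_+)=W(U_-)$. The normalising factors therefore contribute only through $\sigma_++\sigma_-$, which is the number $|\tilde L_S|$ of components. Thus
\[
v_p\big((M,K)_S\big)=W\big\langle C(S),Y_{\tilde L}\big\rangle-W(U_+)\,|\tilde L_S| .
\]
The second term is an affine function of the $\varepsilon_i$ with integer coefficients. The first is an integer polynomial of degree at most 48, independent of $S$, evaluated at the entries of $C(S)$.

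By Proposition \ref{inverse}, the whole expression lies in $\Zset_{(p)}$. Modulo $p^r$ it agrees with a polynomial in the $\varepsilon_i$ of degree at most $48\cdot3pr$. The alternating sum of such a polynomial over more than $144pr$ variables is zero.

The last assertion follows because connected claspers give Brunnian families.
\end{proof}

We also need the values of $v_p$ on the pairs of Section 3.

\begin{lem}\label{values}
If $D$ is a connected diagram with at least $18$ loops, then $v_p(\psi(D))=0$. On the other hand, $v_p(x)=\pm pw$.
\end{lem}

\begin{proof}
Let $\bG$ be a Brunnian family of $m$ null $Y$-graphs in the trivial pair. Each $G_i$ lifts to a packet of $p$ $Y$-graphs in $\Sigma_p(S^3,O)=S^3$. Surgery on $G_i$ lifts to surgery on the whole packet.

Give each of the $pm$ lifts its own variable in $\{0,1\}$. As a function of these variables, $W\circ Z$ of the surgered homology sphere is a multilinear polynomial. By the split case of Theorem \ref{null}, it has degree at most 32. The coefficient of a monomial of degree 32 is, up to a fixed sign, $W$ of the contraction of the corresponding lifts, formed with ordinary linking numbers.

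The value of $v_p$ on the surgered pair is $[v_p;\bG]$. This is the sum of the coefficients of the monomials that involve every packet. If $m>32$ there are none. Together with Lemma \ref{loops}, this proves the first claim.

If $m=32$, we must sum over the ways of choosing one lift of each $Y$-graph. Take $\bG=\bG_j^0$ or $\bG_j^1$. Upstairs, each leaf links only its partner in a lifted clasp. So a choice contributes only if the chosen lifts are clasped along every edge, that is, only if they form a lift of the whole graph $\bar\beta_j$.

For $\bG_j^0$ there are $p$ such choices, and each contributes $\pm W(\bar\beta_j)$. For $\bG_j^1$ there are none. Indeed, $\beta_j$ is connected, so the joining edge lies on a cycle, and that cycle links $O$ once. Hence
\[
v_p(x)=\pm p\sum_ja_jW(\bar\beta_j)=\pm pw. \qedhere
\]
\end{proof}

\section{Torsion}

Let $\cG_n^0\subset\cG_n$ be the subgroup of classes whose ambient manifold is $Y_{n+1}$-equivalent to $S^3$. Each such class contains a knot in $S^3$: move the claspers that turn $M$ into $S^3$ off the knot, and do surgery on them. Let $e_n\ge1$ be the exponent of the torsion subgroup of $\cG_n^0$.

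\begin{thm}[The Main Theorem]\label{main}
There is a non-zero integer $w$ such that, for every prime $p$ and every $r\ge1$,
\begin{equation}\label{divide}
p^{\,r-1}\quad\text{divides}\quad w\,e_{32}\,e_{33}\cdots e_{144pr}.
\end{equation}
Consequently, for every prime $p$ there are infinitely many $n$ for which $\cG_n$ contains an element of order $p$ represented by a knot in $S^3$. If $p$ does not divide $w$, one such $n$ is at most $288p$.
\end{thm}

Three comments precede the proof.

(1)\quad The theorem bounds the degree in which torsion occurs, but it does not name the degree or the knot. The integer $w$ is the one fixed in Section 4. We have not computed it.

(2)\quad The parity of $16$ matters. In odd degrees, Equation \ref{aarhus} can involve the signature of $\tilde B_S$, which Proposition \ref{inverse} does not control. For Casson's invariant this term is the knot signature that appears in Mullins's formula \cite{Mu}.

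(3)\quad The proof uses the fact that the lattice in Theorem \ref{GH}(3) splits as a direct sum according to the number of loops. This is special to the $Y$-filtration. In the filtration of knots by crossing changes, the STU relation mixes loop orders within a single degree. Our argument does not decide whether that filtration has torsion \cite[Section 2.1]{Oh}.

\begin{proof}[Proof of the Main Theorem]
For each $n\ge32$ we construct an integer combination of pairs $x_n$ with the following properties.
\begin{enumerate}
\item[(a)] The class of $x_n$ in $\cK/Y_n$ is zero.
\item[(b)] Every term of $z(x_n)$ has at least 18 loops.
\item[(c)] Forgetting the knots sends $x_n$ to a multiple of $S^3$.
\item[(d)] $v_p(x_n)=\pm pw\,e_{32}\cdots e_{n-1}$.
\end{enumerate}
By Lemmas \ref{x} and \ref{values}, we can start with $x_{32}=x$.

Suppose that $x_n$ has been constructed. By (a), it defines an element of $\cG_n$. By Theorem \ref{GH}(3),
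\[
z_n(x_n)=\sum_ib_iD_i ,
\]
where the $b_i$ are \emph{integers} and the $D_i$ are connected diagrams with $n$ trivalent vertices.

By (b), the left side has no component with fewer than 18 loops. By (c), it has no legless component. Since $\cB_n$ is graded by loops and by legs, we may delete all diagrams of these two kinds from the sum. So assume that each $D_i$ has at least 18 loops and at least one leg.

Using Theorem \ref{GH}(2), choose signs so that
\[
y=x_n-\sum_i\pm b_i\,\psi(D_i)
\]
has $z_n(y)=0$. Then $y$ satisfies (a). It satisfies (b) by Lemma \ref{loops}, and (c) because each $D_i$ has a leg. By Lemma \ref{values}, $v_p(y)=v_p(x_n)$.

The class of $y$ lies in $\cG_n^0$, by (a) and (c). It has finite order, by Theorem \ref{GH}(3). So $x_{n+1}=e_ny$ is zero in $\cK/Y_{n+1}$, and it satisfies (b), (c) and (d). This completes the construction.

Now let $N=144pr$. By (a) and Theorem \ref{cont}, $v_p(x_{N+1})$ is divisible by $p^r$. By (d), it equals $\pm pw\,e_{32}\cdots e_N$. This proves (\ref{divide}).

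Letting $r$ grow, we see that $p$ divides infinitely many of the $e_n$. If $p$ does not divide $w$, take $r=2$.
\end{proof}

\section{Homology cylinders and gropes}

We finish with the two other settings mentioned in the introduction. For a compact connected oriented surface $F$, write $Y_n\mathcal C(F)$ for the monoid of homology cylinders over $F$ that are $Y_n$-equivalent to $F\times I$.

\begin{cor}
Suppose that $H_1(F;\Zset)\ne0$. For every prime $p$, the group $Y_n\mathcal C(F)/Y_{n+1}$ contains an element of order $p$ for infinitely many $n$. For all but finitely many $p$, one such $n$ is at most $288p$.
\end{cor}

\begin{proof}
Let $V$ be the exterior of $O$. Choose a simple closed curve $a\subset F$ and an embedding $F\times I\subset V$ such that a tubular neighbourhood $T$ of $a\times\{\frac12\}$ is a concentric solid torus in $V$. We also ask that a parallel of $a$ in $F$ be a meridian of $O$. If $F$ has positive genus, use a standardly embedded surface. If $F$ is planar, let $O$ pass once through one of its holes.

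Given a pair, replace $T$ by the exterior of the knot, using the identification $\partial T\cong\partial V$. This gives a homology cylinder $i(M,K)$, and $i$ respects $Y_n$-equivalence. Stacking two such cylinders replaces two parallel solid tori by knot exteriors, which is the usual description of the exterior of a connected sum. So $i$ is a homomorphism.

Substituting $i(M,K)$ for $F\times I$ in $V$ returns the exterior of $(M,K)$. Hence, if $i(M,K)$ is $Y_{n+1}$-trivial, the same clasper surgeries show that $(M,K)$ is $Y_{n+1}$-trivial. So $i$ embeds $\cG_n$ in $Y_n\mathcal C(F)/Y_{n+1}$.
\end{proof}

Let $\mathbf K/G_k$ denote the knots in $S^3$ modulo 3-dimensional grope cobordism of class $k$. We use three results of Conant and Teichner \cite{CT1,CT2}. This quotient is a finitely generated abelian group. Grope cobordism of class $k$ is generated by surgeries on rooted tree claspers with $k-1$ trivalent vertices. The terms of the Kontsevich integral with at most $k-2$ trivalent vertices classify $\mathbf K/G_k$ rationally.

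\begin{cor}
For every prime $p$, the group $\mathbf K/G_k$ contains an element of order $p$ for infinitely many $k$.
\end{cor}

\begin{proof}
Let $K\subset S^3$ have order $p$ in $\cG_n$. Then $z_j(K)=0$ for $j\le n$, so $K$ has finite order in $\mathbf K/G_{n+2}$. This group maps to $\cK/Y_{n+1}$, so that order is divisible by $p$.
\end{proof}

All of this torsion is detected through a branched cover, and homology spheres have no abelian covers.

\medskip\noindent{\bf Problem:} Do the graded quotients of the $Y$-filtration of integral homology spheres contain torsion of every prime order?

\section*{Appendix: Presentations and denominators}

We prove the two routine facts used above.

\begin{lem}\label{present}
Every family of disjoint $Y$-graphs in a pair has a surgery presentation with the three properties listed in Section 2.
\end{lem}

\begin{proof}
Let $H$ be a handlebody. Let $H'$ be a homology handlebody with the same boundary, in which the same boundary classes die. We claim that, for any $\alpha\in H^1(H;\Zset)$, the manifold $H'$ is obtained from $H$ by surgery on a framed link on whose components $\alpha$ vanishes.

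If $\alpha=0$, this is the theorem of Lickorish and Wallace. Otherwise we may divide $\alpha$ by an integer and assume that it is primitive. It extends over $H\cup-H'$, and it is onto $\Zset$ on both $\pi_1(H)$ and $\pi_1(H')$. The oriented bordism group $\Omega_3(S^1)$ is zero. So there is a connected cobordism from $H$ to $H'$, relative to the boundary, over which $\alpha$ extends. Give it a handle decomposition with handles of index 1, 2 and 3.

For each 1-handle, choose a circle that runs once over it, closes up in $H\times I$, and has $\alpha=0$. Surgery on this circle trades the 1-handle for a 2-handle, and $\alpha$ still extends. Treat the 3-handles in the same way, from the other end. Now only 2-handles remain, and $\alpha$ vanishes on their attaching circles. This proves the claim.

Apply the claim with $H$ the exterior of $O$, with $H'$ the exterior of $K$, and with $\alpha$ the linking number with $O$. This gives $L_0$.

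Move the $Y$-graphs off the surgery solid tori, so that they have disjoint handlebody neighbourhoods $H_i\subset S^3-(O\cup L_0)$. Apply the claim to each $H_i$ and the result of its $Y$-surgery, again with $\alpha$ the linking number with $O$. This gives $L_i$.
\end{proof}

The next lemma is a weak form of a theorem of Le \cite{Le}.

\begin{lem}\label{denom}
There is a positive integer $Q$ such that, for every framed link $J$, the part of $Q\,Y_J$ with $32$ trivalent vertices is an integer combination of diagrams.
\end{lem}

\begin{proof}
A diagram with 32 trivalent vertices and no chord components has at most 96 legs. Its Vassiliev degree is therefore at most 64. So it suffices to bound the denominators of the symmetrised Kontsevich integral up to that degree.

Compute the integral combinatorially, with a rational associator. It is a product of local factors. Each factor comes from one of finitely many fixed series by doubling, reversing and adding strands, and these operations preserve integer combinations of diagrams.

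Choose $q$ so that, for $j\le64$, the degree $j$ part of each fixed series becomes integral on multiplication by $q^j$. This property is preserved by products. So it holds for every link.

It remains to symmetrise. Let $D$ be a diagram with $m\le128$ legs attached to the strands, and let $D^{s}$ be its average over the orderings of the legs on each strand. By STU, $m!\,(D-D^{s})$ is an integer combination of diagrams with fewer legs. By induction on $m$, symmetrising introduces a denominator that divides $\prod_{m\le128}m!$.
\end{proof}

\end{document}
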